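\documentclass[12pt,leqno]{article}
\usepackage[margin=1.3in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{tw}{Theorem}
\newtheorem{de}[tw]{Definition}
\newtheorem{lem}[tw]{Lemma}
\newtheorem{prop}[tw]{Proposition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}

\title{On the growth of the uniformity function of $L^p$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for $1<p<\infty$, $p\neq 2$, the uniform approximation property
of $L^p$ does not hold with polynomial bounds. For large $n$ we construct a set
of at most $n$ Walsh functions such that every operator of bounded norm which
fixes them has rank at least $\exp(n^{c})$, where $c=c(p)>0$. Up to the value
of $c$ this matches the known upper bound. An example shows that sets which
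serve this purpose in $L^1$ may fail completely in $L^p$.
\end{abstract}

\section{Introduction}

Let $X$ be a real or complex Banach space. Denote by $k_X(n,K)$ the least $k$
such that for every subspace $E\subset X$ with $\dim E\le n$ there is an
operator $T:X\to X$ satisfying
\[
T|_E=\mathrm{id}_E,\qquad \|T\|\le K,\qquad \rank T\le k .
\]
The space $X$ has the \emph{uniform approximation property} if this number is
finite for some $K$ and all $n$, and $k_X$ is called its \emph{uniformity
function}. The notion is due to Pe\l czy\'nski and Rosenthal \cite{PR}, whose
argument gives for $L^p=L^p[0,1]$ the bound
\begin{equation}\label{upper}
k_{L^p}(n,K)\le\exp(C_K\,n\log n)\qquad(K>1,\ n\ge2).
\end{equation}
The translation invariant counterpart is the theorem of Bo\.zejko and
Pe\l czy\'nski \cite{BP}, for which Bourgain \cite{B} obtained a bound
exponential in $n$. Figiel, Johnson and Schechtman \cite{FJS} proved that in
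$L^1$ exponential growth cannot be avoided.

The reflexive case looks different. In Hilbert space orthogonal projections
give $k_{L^2}(n,1)=n$, and the span of the Rademacher functions, which is badly
placed in $L^1$, is complemented in $L^p$ for $1<p<\infty$. This leads to the
following problem: \emph{given $1<p<\infty$, $p\ne2$, is there a $K$ for which
$k_{L^p}(n,K)$ grows polynomially in $n$?} As far as we know it goes back to
\cite{FJS}; see also \cite{JP} and the survey \cite{JS}. Johnson and Pisier
\cite{JP} excluded linear growth by showing that it characterizes weak Hilbert
spaces. We know of no earlier superpolynomial lower bound. In this paper we
answer the question in the negative for every $p\neq 2$, and show that the
growth is of stretched exponential type.

Throughout we fix $1<p<\infty$, $p\neq2$, and put
\[
\theta=\Big|\frac12-\frac1p\Big|,\qquad c=\frac{\theta}{400},\qquad
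K_n=n^{c/\log\log n}.
\]
The words ``sufficiently large'' refer to a threshold depending only on $p$.
We start with invariant operators. Let $\Gamma$ be the dual of the Cantor
group, and for a function $\varphi$ on $\Gamma$ let $\|\varphi\|_{M_p}$ be its
norm as a Fourier multiplier of $L^p$.

\begin{tw}\label{t1}
For every sufficiently large $n$ there is a set $\Lambda\subset\Gamma$ with
$\#\Lambda\le n$ and the following property. If $\|\varphi\|_{M_p}\le K_n$ and
$\mathrm{Re}\,\varphi\ge\frac12$ on $\Lambda$, then $|\varphi|\ge\frac18$ at no
fewer than $\exp(n^c)$ points.
\end{tw}

For arbitrary operators the result reads as follows.

\begin{tw}\label{t2}
For every sufficiently large $n$ and all $1\le K\le K_n$,
\[
k_{L^p}(n,K)\ge\exp(n^{c}).
\]
In particular, by \eqref{upper}, for each fixed $K>1$ the quantity
$\log\log k_{L^p}(n,K)$ has exact order $\log n$.
\end{tw}

The set $\Lambda$ has to be built with some care. In Section 6 we show that a
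random set, which does the job for $p=1$, spans a well complemented subspace of
$L^p$.

The method resembles one in the paper of Ohrysko and Wojciechowski \cite{OW} on
Wiener--Pitt sets (continued, for measures on other groups, in \cite{OSW1} and
\cite{OSW2}). Their Lemma 8 says that the Fourier coefficients of a measure of
bounded norm cannot be large on a big finite set and very small outside it.
They restrict the coefficients to an arithmetic progression, which does not
increase the norm, apply a test polynomial whose effect is controlled through
an $L^2$ estimate, and then use the lemma on a sequence of scales with summable
losses. Their test polynomial is the Bo\.zejko--Pe\l czy\'nski kernel, and the
jump is detected by Littlewood's inequality. Our argument concerns
multipliers of $L^p$ and bears on the kernel itself: a multiplier which cannot
jump, and is large on $\Lambda$, has to remain large much further away.
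Littlewood's inequality is not available in $L^p$, where intervals define
uniformly bounded projections. Its place is taken by Lemma \ref{jump}, which
pairs a flat polynomial with a Dirichlet kernel.

Three ideas are borrowed. Comparing averaged diagonal entries of an
operator along a chain of sets is the method of Enflo \cite{E} and Davie
\cite{D}; see also Lafforgue and de la Salle \cite{LS}. The use of random signs
to contrast disjoint sets with overlapping ones, in Lemma \ref{jump}, is
modelled on Fefferman's theorem on the ball multiplier \cite{F}. Finally,
Section 3 is a hybrid argument in the sense of \cite{NW}, and its subspaces are
the spaces of derivatives which appear in multiplicity codes \cite{KSY}. None
of these results is needed in the proofs.

Section 2 contains the lemma on jumps. In Section 3 we iterate it to obtain a
small set on which every multiplier has almost its mean value. Section 4
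reduces general operators to multipliers, and both theorems are proved in
Section 5.

\section{Preparatory lemmas}

All vector spaces over finite fields are finite, and ``linear'' means linear
over $\F_2$. The dual $V^*$ of a space $V$ over $\F_2$ carries the uniform
probability measure. Its characters are the Walsh functions
$w_v(x)=(-1)^{x(v)}$, $v\in V$. For a scalar function $\varphi$ on $V$ we define
$T_\varphi$ by $T_\varphi w_v=\varphi(v)w_v$, and $\|\varphi\|_{M_p}$ is the
norm of $T_\varphi$ on $L^p(V^*)$. Clearly $|\varphi(v)|\le\|\varphi\|_{M_p}$.

The operator $T_\varphi$ is symmetric for the pairing
$\langle f,g\rangle=\int fg$, so $\|\varphi\|_{M_p}=\|\varphi\|_{M_{p'}}$, where
$1/p+1/p'=1$. The results of Sections 2 and 3 involve $p$ only through this
norm and $\theta$. We therefore assume in these two sections that $p>2$, so
that $\theta=\frac12-\frac1p$.

\begin{de}
For a real measure $\sigma$ on $V$ we write
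$\sigma(\varphi)=\sum_v\sigma(v)\varphi(v)$ and
\[
\|\sigma\|_*=\sup\{|\sigma(\varphi)|:\ \|\varphi\|_{M_p}\le1\}.
\]
The image of $\sigma$ under a map $\pi$ is denoted by $\pi\sigma$, the uniform
probability measure on a set $S$ by $u_S$, and the average over a parameter $y$
from a finite set by $\E_y$.
\end{de}

For a subspace $U\subset V$ with annihilator $U^\perp\subset V^*$ we have
\begin{equation}\label{ann}
\sum_v u_U(v)w_v=\one_{U^\perp}.
\end{equation}
The first lemma is standard. It is analogous to the restriction to arithmetic
progressions.

\begin{lem}\label{pull}
Let $\pi:W\to V$ be linear. Then
$\|\varphi\circ\pi\|_{M_p}\le\|\varphi\|_{M_p}$ for every function $\varphi$ on
$V$. Consequently $\|\pi\sigma\|_*\le\|\sigma\|_*$ for every real measure
$\sigma$ on $W$.
\end{lem}

\begin{proof}
If $\pi$ is injective, then $\pi^*:V^*\to W^*$ is onto. Hence
$f\mapsto f\circ\pi^*$ embeds $L^p(W^*)$ isometrically in $L^p(V^*)$. It sends
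$w_v$ to $w_{\pi v}$, so it intertwines $T_{\varphi\circ\pi}$ and $T_\varphi$,
and the inequality follows. In general write $W=W_0\oplus\ker\pi$. On
$W^*=W_0^*\times(\ker\pi)^*$ the operator $T_{\varphi\circ\pi}$ acts in the
first variable only, with the multiplier $\varphi\circ\pi|_{W_0}$. Fubini's
theorem reduces the claim to the injective case. The last assertion holds
because $(\pi\sigma)(\varphi)=\sigma(\varphi\circ\pi)$.
\end{proof}

\begin{lem}\label{pair}
Let $\sigma$ be a real measure supported in $S\subset V$, and put
$f=\sum_v\sigma(v)w_v$, $g=\sum_{v\in S}w_v$. Then
$\|\sigma\|_*\le\|f\|_p\|g\|_{p'}$.
\end{lem}

\begin{proof}
We have $\sigma(\varphi)=\langle T_\varphi f,g\rangle$. Apply H\"older's
inequality.
\end{proof}

The next lemma is our main tool. It says that, on average, a multiplier cannot
jump when each member of a suitable family of subspaces is enlarged by a common
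direction. Only a few vectors of each subspace are prescribed, and the rest of
it may depend on the parameter in any way.

\begin{lem}\label{jump}
Let $F$ be a field with $q=2^s$ elements, $V$ a vector space over $F$, $j\ge1$,
and $t,h_1,\dots,h_j\in V$. For every $b\in F^j$ let $U_b$ be an $F$-subspace of
$V$ containing the vectors $h_i+b_it$, $i=1,\dots,j$. Then
\[
\big\|\E_b\,(u_{U_b}-u_{U_b+Ft})\big\|_*\le q^{\frac12-\theta j}.
\]
\end{lem}

\begin{proof}
Put $B=F^j$, $L=\#B=q^j$, $H=F^j\times F$, and consider the hyperplanes
\[
H_b=\Big\{\Big(\alpha,\sum_i\alpha_ib_i\Big):\ \alpha\in F^j\Big\}\subset H,
\qquad b\in B.
\]
Let $W=\F_2^B\oplus H$, and let $(\epsilon_b)_{b\in B}$ be the standard basis of
$\F_2^B$. We first estimate the measure
\[
\rho=\E_b\,\delta_{\epsilon_b}\otimes(u_{H_b}-u_H)
\]
on $W$. It is supported in $S=\{\epsilon_b:b\in B\}\times H$. The characters
$r_b=w_{\epsilon_b}$ are independent Rademacher functions. By \eqref{ann}, the
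polynomials of Lemma \ref{pair} are
\[
f=\frac1L\sum_b r_b\otimes\one_{H_b^\perp\setminus\{0\}},\qquad
g=\Big(\sum_b r_b\Big)\otimes \big(\#H\cdot\one_{\{0\}}\big).
\]
For $b\neq b'$ the hyperplanes $H_b$ and $H_{b'}$ are different, so
$H_b+H_{b'}=H$ and $H_b^\perp\cap H_{b'}^\perp=\{0\}$. Thus the terms of $f$
have disjoint supports and $\|f\|_p\le1/L$. Since $p'<2$, we have
$\|\sum_br_b\|_{p'}\le\|\sum_br_b\|_2=L^{1/2}$. Therefore
\[
\|g\|_{p'}\le L^{1/2}(\#H)^{1-1/p'}=L^{1/2}(qL)^{1/p},
\]
and Lemma \ref{pair} gives
\begin{equation}\label{model}
\|\rho\|_*\le q^{1/p}L^{-\theta}\le q^{\frac12-\theta j}.
\end{equation}

It remains to transfer this estimate to $V$. Define $A:H\to V$ by
$A(\alpha,\gamma)=\sum_i\alpha_ih_i+\gamma t$. The assumption gives
$A(H_b)\subset U_b$ and $U_b+A(H)=U_b+Ft$. For
$z=(z_b)\in\prod_{b\in B}U_b$ let $\pi_z:W\to V$ be the linear map with
$\pi_z(\epsilon_b,0)=z_b$ and $\pi_z(0,h)=Ah$. Let $z_b$ be uniform on $U_b$ and
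let $h$ be independent of it. Then $z_b+Ah$ is uniform on $U_b$ if $h$ is
uniform on $H_b$, and it is uniform on $U_b+Ft$ if $h$ is uniform on $H$. Hence
\[
\E_b\,(u_{U_b}-u_{U_b+Ft})=\E_z\,\pi_z\rho .
\]
The lemma follows from \eqref{model}, Lemma \ref{pull} and the triangle
inequality.
\end{proof}

\section{The case of multipliers}

We look for measures with small support which no multiplier of moderate norm
can tell from the uniform one.

\begin{de}
A probability measure $\sigma$ on $V$ is an \emph{$\varepsilon$-sample} if
$\|\sigma-u_V\|_*\le\varepsilon$. We denote by $N(m,\varepsilon)$ the least
cardinality of the support of an $\varepsilon$-sample on $\F_2^m$.
\end{de}

Obviously $N(m,0)\le2^m$, and $N$ is nonincreasing in $\varepsilon$. It is
nondecreasing in $m$, by Lemma \ref{pull} applied to a coordinate projection.

The first step replaces a space by a small family of subspaces of much lower
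dimension.

\begin{prop}\label{jets}
Let $F$ be a field with $q=2^s$ elements, let $k$ be a positive even integer and
let $V$ have dimension $2^k$ over $F$. There are $F$-subspaces $U(y)\subset V$,
$y\in F^k$, of dimension at most $2^{k/2}$ over $F$, such that
\[
\big\|\E_y\,u_{U(y)}-u_V\big\|_*\le2^kq^{\frac12-\frac{\theta k}{10}}.
\]
\end{prop}

\begin{proof}
We identify $V$ with the $k$-th tensor power of $F^2$ over $F$, and fix a basis
$e_0,e_1$ of $F^2$. For $y\in F^k$ and $I\subset\{1,\dots,k\}$ put
\[
v_I(y)=\xi_1\otimes\dots\otimes\xi_k,\qquad
\xi_i=\begin{cases}e_1&\text{for }i\in I,\\ e_0+y_ie_1&\text{for }i\notin I.
\end{cases}
\]
For each $y$ the $2^k$ vectors $v_I(y)$ form a basis of $V$. Let $U(y)$ be the
$F$-span of those with $\#I<k/10$. Its dimension is at most
\[
\sum_{j\le k/10}\binom kj\le9^{k/10}\sum_{j=0}^k\binom kj9^{-j}
=\Big(9^{1/10}\cdot\frac{10}9\Big)^k\le2^{k/2}.
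\]

List the remaining sets as $I_1,\dots,I_M$ in order of nondecreasing
cardinality, and put
\[
U^0(y)=U(y),\qquad U^l(y)=U^{l-1}(y)+Fv_{I_l}(y)\quad(1\le l\le M).
\]
Then $U^M(y)=V$ for every $y$.

Consider one step, and write $I=I_l$, $j=\#I\ge k/10$. Fix the coordinates
$y_i$ with $i\notin I$ and regard $b=(y_i)_{i\in I}\in F^j$ as the parameter.
The vector $t=v_I(y)$ does not depend on $b$. For $i\in I$ let $h_i$ be obtained
from the tensor $t$ by replacing its $i$-th factor $e_1$ with $e_0$. This vector
does not depend on $b$ either, and
\[
h_i+y_it=v_{I\setminus\{i\}}(y)\in U^{l-1}(y),
\]
because $I\setminus\{i\}$ has fewer elements than $I$. So Lemma \ref{jump}
applies to the subspaces $U^{l-1}(y)$. Averaging its conclusion over the fixed
coordinates we get
\[
\big\|\E_y\,u_{U^{l-1}(y)}-\E_y\,u_{U^l(y)}\big\|_*
\le q^{\frac12-\theta j}\le q^{\frac12-\frac{\theta k}{10}}.
\]
There are $M\le2^k$ steps, and we add these inequalities.
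\end{proof}

From now on we put
\[
a=\lceil25/\theta\rceil,\qquad\text{so that}\qquad 25/\theta\le a\le26/\theta.
\]

\begin{prop}\label{step}
Let $s,k\ge a$ be integers, with $k$ even, and let $\varepsilon\ge0$. Then
\[
N\big(s2^k,\ \varepsilon+2^{-sk/a}\big)\le2^{sk}\,N\big(s2^{k/2},\ \varepsilon\big).
\]
\end{prop}

\begin{proof}
We apply Proposition \ref{jets} with $q=2^s$. The space $V$ has dimension $s2^k$
over $\F_2$. Since $s,k\ge a$ and $\theta\ge25/a$,
\[
k+\frac s2-\frac{\theta sk}{10}\le\frac{sk}a+\frac{sk}{2a}-\frac{5sk}{2a}
=-\frac{sk}a,
\]
so the error in that proposition is at most $2^{-sk/a}$.

Let $W=\F_2^{s2^{k/2}}$ and let $\sigma$ be an $\varepsilon$-sample on $W$ with
the smallest possible support. For each $y$ choose a linear surjection
$\pi_y:W\to U(y)$. Then $\pi_yu_W=u_{U(y)}$, and Lemma \ref{pull} gives
$\|\pi_y\sigma-u_{U(y)}\|_*\le\varepsilon$. Hence $\E_y\,\pi_y\sigma$ is an
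$(\varepsilon+2^{-sk/a})$-sample on $V$. Its support has at most
$q^k\,\#\supp\sigma$ points.
\end{proof}

We now run through the scales. On the lower ones we use larger fields, in order
to keep every error small.

\begin{tw}\label{sample}
For every sufficiently large integer $r$ and $k=a2^r$,
\[
N\big(2^k,\ r2^{-k/r}\big)\le2^{4ak}.
\]
\end{tw}

\begin{proof}
Put $\tau=k/r$ and, for $0\le i\le r$,
\[
k_i=a2^i,\qquad s_i=a\lceil\tau/k_i\rceil,\qquad m_i=s_i2^{k_i}.
\]
Then $s_0\ge s_1\ge\dots\ge s_r\ge a$ and
\begin{equation}\label{sk}
a\tau\le s_ik_i\le a(\tau+k_i).
\end{equation}
For $1\le i\le r$ the integer $k_i$ is even and
$s_i2^{k_i/2}=s_i2^{k_{i-1}}\le m_{i-1}$. Proposition \ref{step}, the left
inequality in \eqref{sk} and the monotonicity of $N$ give
\[
N\big(m_i,\ i2^{-\tau}\big)\le2^{s_ik_i}\,N\big(m_{i-1},\ (i-1)2^{-\tau}\big).
\]
Starting from $N(m_0,0)\le2^{m_0}$ and using $m_r\ge2^k$ we obtain
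\[
\log_2N\big(2^k,\ r2^{-\tau}\big)\le m_0+\sum_{i=1}^rs_ik_i .
\]
By \eqref{sk} the sum is at most $a(r\tau+2k)=3ak$. Finally,
$m_0\le(k/r+a)2^a\le ak$ when $r$ is large.
\end{proof}

\section{Reduction to the case of multipliers}

The passage from operators to multipliers is the usual averaging over
translations. It may destroy the bound on the rank, but it preserves the trace,
and this is all we need. In this section any exponent $1\le p<\infty$ is
allowed.

\begin{lem}\label{trace}
Let $S$ be an operator on $L^p(V^*)$ and let
$\varphi(v)=\langle Sw_v,w_v\rangle$. Then
\[
\|\varphi\|_{M_p}\le\|S\|\qquad\text{and}\qquad
\#V\cdot|u_V(\varphi)|\le\|S\|\cdot\rank S .
\]
\end{lem}

\begin{proof}
Let $R_x$ be the translation by $x\in V^*$. It is an isometry and
$R_xw_v=w_v(x)w_v$. Orthogonality of characters gives
$\E_x\,R_xSR_x=T_\varphi$, which proves the first inequality. Next,
$\#V\cdot u_V(\varphi)$ is the trace of $S$. The operator $S$ has at most
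$\rank S$ nonzero complex eigenvalues, counted with multiplicity, and each has
modulus at most $\|S\|$.
\end{proof}

\begin{prop}\label{red}
Let $\sigma$ be an $\varepsilon$-sample on $V$, and suppose that
$K\varepsilon\le\frac14$ and $\#\supp\sigma\le n$. Then
\[
k_{L^p}(n,K)\ge\frac{3\,\#V}{4K}.
\]
\end{prop}

\begin{proof}
Divide $[0,1]$ into $\#V$ intervals of equal length. This gives an isometric
embedding $J:L^p(V^*)\to L^p$ and, by averaging over the intervals, a
contraction $P:L^p\to L^p(V^*)$ with $PJ=\mathrm{id}$. Let $E$ be the span of
the functions $Jw_v$, $v\in\supp\sigma$, and let $T$ be an operator on $L^p$
with $T|_E=\mathrm{id}_E$ and $\|T\|\le K$.

Apply Lemma \ref{trace} to $S=PTJ$. The function $\varphi$ equals $1$ on
$\supp\sigma$ and $\|\varphi\|_{M_p}\le K$. Thus $\sigma(\varphi)=1$ and
$|u_V(\varphi)|\ge1-K\varepsilon\ge\frac34$. It follows that
$\rank T\ge\rank S\ge3\,\#V/(4K)$.
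\end{proof}

\section{Proofs of the Main Theorems}

Both proofs use the same sample. Given a large $n$, let $r$ be the largest
integer such that $k=a2^r$ satisfies $4ak\le\log_2n$. Put $m=2^k$, $V=\F_2^m$
and $\varepsilon=r2^{-k/r}=rm^{-1/r}$. By Theorem \ref{sample} there is an
$\varepsilon$-sample $\sigma$ on $V$ whose support $\Lambda$ has at most $n$
points.

The maximality of $r$ gives $k>(\log_2n)/(8a)\ge(\theta/208)\log_2n$, so
$m\ge n^{\theta/208}$. Moreover $r\le\log_2\log_2n\le\frac32\log\log n$ for
large $n$. Hence
\[
\varepsilon\le\tfrac32\,(\log\log n)\; n^{-\theta/(312\log\log n)}.
\]
Since $c=\theta/400$, for all sufficiently large $n$ we have
\begin{equation}\label{final}
K_n\varepsilon\le\frac14\qquad\text{and}\qquad\frac{2^m}{8K_n}\ge\exp(n^c).
\end{equation}

We prove Theorem \ref{t1} first. Regard $V$ as the subgroup of $\Gamma$ formed
by the characters which depend on the first $m$ coordinates. Restricting a
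multiplier to $V$ means restricting the operator to functions of these
coordinates, so it does not increase the norm. Let $\|\varphi\|_{M_p}\le K_n$
and $\mathrm{Re}\,\varphi\ge\frac12$ on $\Lambda$. Then
$|\sigma(\varphi)|\ge\frac12$, and \eqref{final} yields
$|u_V(\varphi)|\ge\frac14$. Let $\beta$ be the proportion of points of $V$ at
which $|\varphi|\ge\frac18$. As $|\varphi|\le K_n$ everywhere, we get
$\frac14\le\frac18+\beta K_n$. The number of such points is therefore at least
$2^m/(8K_n)\ge\exp(n^c)$.\hfill$\square$

\medskip
Theorem \ref{t2} follows from Proposition \ref{red} and \eqref{final}: for
$1\le K\le K_n$,
\[
k_{L^p}(n,K)\ge\frac{3\cdot2^m}{4K}\ge\exp(n^c).
\]
\hfill$\square$

\section{The Example}

Multipliers of $L^1$ are Fourier transforms of measures. Samples for them are
the small-bias sets of \cite{NN}, and a random set is one. The following
example, which rests on standard arguments, shows that this property says
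nothing about $L^p$.

\begin{prop}
Let $\ell\ge\max(p,p')$ be an even integer. For all large $m$ there is a set
$\Lambda\subset V=\F_2^m$ with $\#\Lambda=m^3$ such that
\begin{enumerate}
\item $|u_\Lambda(\varphi)-u_V(\varphi)|\le\frac2m\|\varphi\|_{M_1}$ for every
$\varphi$;
\item $\|\one_\Lambda\|_{M_p}\le\sqrt\ell$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $n=m^3$ independent uniformly distributed points $v_1,\dots,v_n\in V$.
By Hoeffding's inequality, for each $x\ne0$ the bound
\begin{equation}\label{bias}
\Big|\frac1n\sum_{i=1}^nw_{v_i}(x)\Big|\le\frac2m
\end{equation}
fails with probability at most $2e^{-2m}$. The probability that some nonempty
subfamily of at most $\ell$ of the points has sum zero is at most
$(n+1)^\ell2^{-m}$. For large $m$ we can therefore fix the points so that
\eqref{bias} holds for all $x\neq0$ and any $\ell$ of them are linearly
independent. In particular they are distinct. Let $\Lambda$ be their set.

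Write $\varphi(v)=\sum_x\mu(x)w_v(x)$. Then
$\|\varphi\|_{M_1}=\sum_x|\mu(x)|$ and $u_V(\varphi)=\mu(0)$, so \eqref{bias}
gives the first assertion.

For the second we may assume $p>2$. Any $\ell$ of the functions $w_{v_i}$ are
independent, so their linear combinations have the same $L^\ell$ norms as those
of Rademacher functions. For the orthogonal projection $Q=T_{\one_\Lambda}$,
Khintchine's inequality gives
\[
\|Qf\|_p\le\|Qf\|_\ell\le\sqrt\ell\,\|Qf\|_2\le\sqrt\ell\,\|f\|_p .\qedhere
\]
\end{proof}

By Lemma \ref{trace}, an operator on $L^1(V^*)$ of norm $K\le m/4$ which fixes
these $m^3$ characters has rank at least $2^m/(2K)$. In $L^p(V^*)$ the same
characters are fixed by a projection of rank $m^3$ and norm at most
$\sqrt\ell$. Thus Theorem \ref{t1} depends on the additive structure which
Proposition \ref{jets} puts into $\Lambda$.

\section{Final remarks}

\begin{enumerate}
\item We have not found the exact growth of $k_{L^p}(n,K)$. The constant $400$
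is not optimized, but our argument does not bring the exponent $c$ close to
$1$. We do not know whether the bound $\exp(\delta(K)n)$, valid in $L^1$, holds
for $1<p<\infty$, $p\neq2$.

\item Some restriction on $K$ is necessary in Theorem \ref{t2}. By a theorem of
Lewis \cite{L}, every $n$-dimensional subspace of $L^p$ is the range of a
projection of norm at most $n^\theta$. We do not know whether $K_n$ can be
replaced by a small positive power of $n$.

\item The operator need not fix the functions exactly. If
$\|TJw_v-Jw_v\|_p\le\frac12$ for all $v\in\Lambda$, then in the proof of
Proposition \ref{red} we get $|u_V(\varphi)|\ge\frac14$, and still
$\rank T\ge\exp(n^c)$.

\item Proposition \ref{red} uses only a factorization of the identity of
$\ell_p^M$. If for every $M$ this identity factors through a Banach space $X$
with constant $\lambda$, then $k_X(n,K)\ge\exp(n^c)$ for large $n$ and
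$\lambda K\le K_n$. This covers $\ell_p$, the Hardy space $H^p$ and the Schatten
class $S_p$.

\item Our subspace is translation invariant on the Cantor group, and the proof
relies on the abundance of finite subgroups in its dual. We leave open whether
Theorem \ref{t1} holds, with some $c>0$, for multipliers on the circle.
\end{enumerate}

\end{document}
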